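# The Minimax Risk of Regression over RKHSs when the Design Is Unknown

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to universal constants, the minimax risk of reproducing kernel Hilbert space (RKHS) regression over all covariate distributions whose kernel operator has eigenvalues below a given sequence $(\mu_j)$. The result holds for every sequence, sample size and noise level, and for every concave bound on the approximation error of a bounded regression function. The risk is governed by $\sum_j\min(1,\mu_j/\lambda)^2$, which can be much smaller than the usual effective dimension $\sum_j\min(1,\mu_j/\lambda)$. Ivanov, Tikhonov and spectral cut-off regularisation pay for the usual effective dimension, and they can be polynomially suboptimal even for bounded kernels. For $\mu_j=j^{-1/p}$, the classical rate extends from $p<1$ to $p<2$, and uniform consistency is impossible for $p\ge2$. The same formula gives the value of unlabelled covariates. The upper bound comes from a constrained least-squares estimator which has exponential tails and adapts over any countable collection of kernels.

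**Keywords:** Adaptive Estimation, Effective Dimension, Minimax Risk, RKHS Regression.

## 1 Introduction

The difficulty of a nonparametric regression problem depends on the size of the function class in $L^2(P)$, where $P$ is the distribution of the covariates. For an RKHS, this size is described by the eigenvalues $\mu_1\ge\mu_2\ge\dots$ of the integral operator of the kernel. The statistician knows the kernel but not $P$. Hence the norm in which the error is measured is unknown, and so are the eigenfunctions which should be used for estimation.

Page and Grünewälder [19] meet this obstacle when applying the Goldenshluger–Lepski method to least-squares estimators constrained to RKHS balls. They obtain the adaptive rate $n^{-\beta/(1+\beta)}$ for a regression function in an interpolation space of order $\beta$. This is the rate for the least favourable spectrum of a bounded kernel. In this paper, we find the best possible risk for each spectrum, and we construct an estimator which adapts to the spectrum.

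Three notions of dimension are involved:
$$N_1(\lambda)=\sum_j\min\Big(1,\frac{\mu_j}\lambda\Big),\qquad N_2(\lambda)=\sum_j\min\Big(1,\frac{\mu_j}\lambda\Big)^2,\qquad N_\infty(\lambda)=\#\{j:\mu_j\ge\lambda\}.\tag{1}$$
The first is within a factor of two of the effective dimension $\sum_j\mu_j/(\mu_j+\lambda)$, on which the standard upper bounds are based. The standard lower bounds are based on the last. The two agree up to constants only under regularity conditions on the spectrum. We show that the correct quantity in general is $N_2$.

Suppose that we observe $m$ covariates, of which $n$ have responses. The usual regression problem is the case $m=n$. Suppose also that the regression function is bounded by $C$, that its approximation error at regularisation level $\lambda$ is at most $\omega(\lambda)$, and that the noise is $\sigma^2$-subgaussian. Our main result, Theorem 1, shows that the minimax squared $L^2(P)$ error is of order
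$$\inf_{\lambda>0}\Big(\omega(\lambda)+\frac{(\sigma^2+C^2)N_\infty(\lambda)}n+\frac{C^2N_2(\lambda)}m\Big),\tag{2}$$
unless the zero estimator does better. The last term is the price of not knowing $P$, and it is present even without noise.

Theorem 2 shows that the usual kernel estimators, however they are tuned, cannot improve on (2) with $N_1$ in place of $N_2$. In Corollary 5 the kernel is bounded by a constant, and these estimators have risk of order at least $n^{-2/3}$. The minimax risk there is of order $n^{-4/5}$, and it would be of order $n^{-1}$ if $P$ were known. Theorem 4 gives the minimax risk, up to logarithms, under a prescribed bound on the kernel.

Our upper bounds for unknown $P$ all follow from one oracle inequality, Theorem 6. It places no conditions on the eigenfunctions, and it needs only a square-integrable kernel. It holds over collections of kernels which need not be nested, a case left open in [19].

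### 1.1 Literature Review

Risk bounds in terms of the effective dimension go back to [28] and [5]. They are extended to spectral methods in, for example, [7], and to regression functions outside the RKHS in [23, 8] under embedding conditions. Adaptation to the effective dimension by Lepski's method is studied in [17]. Matching lower bounds are known for polynomial decay [5], for regular kernels [26], and when $\mu_{2j}/\mu_j$ is suitably bounded above and below [4]. In these settings, $N_1$ and $N_\infty$ are comparable.

Blanchard and Mücke [4] ask for the minimax rate under assumptions on the spectrum which are as weak as possible, and theirs is the work closest in aim to ours. Pathak, Wainwright and Xiao [20] determine the minimax risk over an ellipsoid for any one given design distribution. Their estimator depends on that distribution. For finite-dimensional models, [16] shows that non-linear estimators can remove all assumptions on the design.

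Sums of squared eigenvalues have appeared in related problems. A quantity equivalent to $N_2$ controls the variance of ridge regression in [11], once the sample size exceeds a multiple of $N_1$. Koltchinskii and Giné [13] remove the diagonal of a kernel matrix to estimate the spectrum of a Hilbert–Schmidt operator. Removing or imputing the diagonal is used for principal component analysis in [1, 27]. In particular, a Hilbert–Schmidt norm enters the signal-to-noise ratio for clustering subgaussian mixtures in [1]. We are not aware of an earlier distribution-free upper bound or minimax lower bound for regression in terms of $N_2$.

Our proofs borrow several ideas.

- Reducing the norm of a random matrix by factorisation and deletion of rows is developed for independent entries in [14, 21].
- The Gaussian rounding in Lemma 10 is that of [18]. It is combined with truncation for robust mean estimation in [6].
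- Lemma 11(ii) is a decoupling argument similar to that in [12].
- Sampling coordinates to obtain packing bounds without logarithms goes back to [9], and selection among nets of bounded metric dimension follows [3].
- We pass from sample points to $L^2(P)$ by the suffix averaging of [2].

## 2 Problem Definition

Let $S$ be a standard Borel space and let $(X_i,Y_i)$ for $1\le i\le m$ be i.i.d. copies of $(X,Y)\in S\times\mathbb R$, with $X\sim P$. We observe all of the $X_i$, and we observe $Y_i$ for $i\le n$, where $1\le n\le m$. Let $g(X)=\mathbb E(Y\mid X)$. The risk of an estimator $\hat g$ is $\mathbb E\|\hat g-g\|^2_{L^2(P)}$. For known $C>0$ and $\sigma\ge0$, we assume

**(g1)** $|g|\le C$ almost everywhere.

**(Y)** $\mathbb E(\exp(t(Y-g(X)))\mid X)\le\exp(\sigma^2t^2/2)$ for all $t\in\mathbb R$.

We write $v=\sigma^2+C^2$. The letters $c$ and $D$ denote positive universal constants, which may change from line to line.

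A kernel is a symmetric measurable function $k:S\times S\to\mathbb R$. Its integral operator on $L^2(P)$ is denoted by $T_k$. We use one of two assumptions.

**(k1)** $k\in L^2(P\otimes P)$ and $T_k$ is non-negative definite.

**(k2)** $k$ is the reproducing kernel of a separable RKHS $H$, and $k(X,X)\le\kappa$ almost surely.

Under (k1), let $\mu_j$ be the positive eigenvalues of $T_k$ in non-increasing order, with orthonormal eigenfunctions $\phi_j$. Assumption (k2) implies (k1). It also implies $\sum_j\mu_j\phi_j(X)^2\le\kappa$ almost surely, by Bessel's inequality, because the $\mu_j^{1/2}\phi_j$ have versions which are orthonormal in $H$ (Lemma 2.12 of [24]).

The approximation error is
$$A(\lambda)=\lambda\langle g,(T_k+\lambda)^{-1}g\rangle_{L^2(P)}.$$
Under (k2), this equals $\inf_{f\in H}(\|f-g\|^2_{L^2(P)}+\lambda\|f\|_H^2)$. In particular, $A(\lambda)\le B^2\lambda^\beta$ if $g$ has norm at most $B$ in the interpolation space $[L^2(P),H]_{\beta,\infty}$. The same holds with $\beta=1$ if $\|g\|_H\le B$.

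Let $f_\lambda=\sum_{j\le N_\infty(\lambda)}w_j\mu_j^{1/2}\phi_j$ be the projection of $g$ onto the first $N_\infty(\lambda)$ eigenfunctions. Since $\min(1,\lambda/\mu)\le2\lambda/(\mu+\lambda)$, we have
$$\|f_\lambda-g\|^2_{L^2(P)}+\lambda\|w\|^2\le2A(\lambda).\tag{3}$$

## 3 Regression for a Fixed RKHS

Fix a non-increasing sequence $\bar\mu_j\to0$ with $\bar\mu_1>0$. Fix also a continuous, concave, non-decreasing function $\omega$ on $[0,\infty)$ which vanishes only at $0$. We assume

**($\mu$)** $\mu_j\le\bar\mu_j$ for all $j$.

**(g2)** $A(\lambda)\le\omega(\lambda)$ for all $\lambda>0$.

The minimax risk is
$$\mathcal R=\sup_{(S,k)}\ \inf_{\hat g}\ \sup\ \mathbb E\|\hat g-g\|^2_{L^2(P)},$$
where the inner supremum is over the distributions of $(X,Y)$ satisfying (g1), (g2), (Y), (k1) and ($\mu$). For a non-negative function $N$, define
$$\Phi(N)=\min\Big\{C^2,\ \omega(\bar\mu_1),\ \inf_{\lambda>0}\Big(\omega(\lambda)+\frac{vN_\infty(\lambda)}n+\frac{C^2N(\lambda)}m\Big)\Big\}.$$
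Inside $\Phi$, all dimensions are computed from $\bar\mu$. The first two terms correspond to the zero estimator.

**Theorem 1.** *For all $\bar\mu$, $\omega$, $C$, $\sigma$ and $1\le n\le m$, we have*
$$c\,\Phi(N_2)\le\mathcal R\le D\,\Phi(N_2).$$
*If the estimator may depend on $P$, the same bounds hold with $\Phi(0)$ in place of $\Phi(N_2)$. The lower bounds hold for the linear kernel on $\ell^2$ and finitely supported $P$.*

For the lower bound, we arrange the small eigenvalues into blocks and give each coordinate a hidden sign. A non-zero covariate contains one coordinate from each block, and $g$ is the leading eigenfunction. Nothing can be said about the sign of $g$ at a new covariate unless it shares a coordinate with an earlier one. The number of observations needed for such a coincidence is determined by $N_2$.

We now compare $\mathcal R$ with the risk of the usual estimators. Call $\hat h$ a *shrinkage estimator* if it lies in the span of the $k(X_i,\cdot)$ for $i\le n$ and its RKHS norm is at most that of the minimum-norm least-squares solution. This includes the constrained estimators of [19], ridge regression, spectral cut-off and gradient flow. The tuning parameter may be chosen in any way from the data, and even from $P$.

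**Theorem 2.** *Let $m=n$ and let $k$ be the linear kernel on $\ell^2$. Every shrinkage estimator, with or without clipping to $[-C,C]$, has maximum risk at least $c\,\Phi(N_1)$ over the distributions above.*

For polynomial decay, there are thresholds at the trace class and at the Hilbert–Schmidt class.

**Corollary 3.** *Let $\bar\mu_j=j^{-1/p}$, let $\omega(\lambda)=\lambda^\beta$ for $\beta\in(0,1]$ and let $C=\sigma=1$. The following hold with constants depending only on $p$ and $\beta$.*

1. *If $p<2$, then $\mathcal R\asymp n^{-\beta/(\beta+p)}$ for all $m\ge n$.*
2. *If $p\ge2$, then $\mathcal R\asymp1$ for all $m\ge n$.*
3. *If $P$ is known, the minimax risk is of order $n^{-\beta/(\beta+p)}$ for all $p>0$.*
4. *If $p\ge1$ and $m=n$, the maximum risk of every shrinkage estimator is bounded away from zero.*

### 3.1 The Minimax Risk for a Bounded Kernel

The kernel is bounded on the support of each distribution used for Theorem 1, but the bound is not fixed in advance. Let $\mathcal R_\kappa$ be the minimax risk with (k2) in place of (k1). The smallest eigenvalues then cease to contribute. Define
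$$N_{2,\kappa}(\lambda)=\sum_{j\,:\,m\lambda^2/\kappa\le\mu_j<\lambda}(\mu_j/\lambda)^2 .$$

**Theorem 4.** *We have $\mathcal R_\kappa\le D\log^2(2m)\,\Phi(N_{2,\kappa})$. If $\sum_j\bar\mu_j\le\kappa$ and $\sigma\ge C$, then also $\mathcal R_\kappa\ge c\,\Phi(N_{2,\kappa})$.*

The three dimensions in (1) can give three different powers of $n$ even when $\kappa$ is a constant.

**Corollary 5.** *Let $n\ge2$, $\bar\mu_1=1$, $\bar\mu_2=\dots=\bar\mu_{n+1}=n^{-2}$ and $\bar\mu_j=0$ for $j>n+1$. Let $\omega(\lambda)=\lambda^{1/2}$, $C=\sigma=1$ and $\kappa=256$. Then*
$$\mathcal R_\kappa\asymp n^{-1}+(n^3m)^{-1/5}.$$
*For $m=n$ this is of order $n^{-4/5}$, while every shrinkage estimator has maximum risk at least $cn^{-2/3}$ over the same class. If $P$ is known, the minimax risk is of order $n^{-1}$.*

## 4 Regression for a Collection of RKHSs

Let $\mathcal K$ be a countable set of kernels with weights $\pi_k>0$ such that $\sum_k\pi_k\le1$. We describe the estimator for $C=1$. In general, we divide the responses by $C$ and multiply the result by $C$.

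We first estimate $g$ at the points of a list $x_1,\dots,x_M$, in which a set $L$ of $l$ positions carries responses. For a symmetric function $h$, let $[h]$ be the matrix with entries $h(x_i,x_j)$ for $i\ne j$ and zero diagonal. For $G\subseteq\{1,\dots,M\}$, let $Q_G$ be the matrix $Q$ with the rows and columns outside $G$ set to zero. We say that these indices are deleted. Unmarked norms are Euclidean norms of vectors and operator norms of matrices.

For integers $1\le a\le d$, let $s_d=vdM/l$. We call $u\in[-1,1]^M$ *$(k,a,d)$-admissible* if there exist

- a set $G\subseteq\{1,\dots,M\}$,
- a matrix $\Psi\in\mathbb R^{M\times\lfloor d/a\rfloor}$ and a vector $w\in\mathbb R^{\lfloor d/a\rfloor}$, and
- a matrix $F$ with at most $a$ non-zero entries in each row and column,

such that
$$|G^c|+\sum_{i\in G}(u-\Psi w)_i^2+a\,\big\|([k]-\Psi\Psi^{\mathsf T}-F)_G\big\|\,\|w\|^2\le s_d.\tag{4}$$

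This constraint takes the place of an RKHS ball. We may replace the kernel matrix by any low-rank approximation, and a better approximation permits a larger norm $\|w\|$. The approximation is judged after ignoring a few points and a few entries in each row. For Theorem 1, only $a=1$ and diagonal $F$ are needed. Ignoring the diagonal removes the trace from the bounds, and ignoring about $N_2(\lambda)$ points removes the need for moment assumptions.

### 4.1 The Adaptive Estimator

Let $\mathcal N_{k,a,d}$ be a maximal set of admissible vectors in the grid $(M^{-1}\mathbb Z)^M$ with pairwise distances at least $84s_d^{1/2}$, chosen greedily in lexicographic order. It is non-empty because $0$ is admissible. Let $\hat u$ minimise
$$\sum_{i\in L}(Y_i-u_i)^2+8v\big(17d+\log(1/\pi_k)\big)\tag{5}$$
over $k\in\mathcal K$, $1\le a\le d$ and $u\in\mathcal N_{k,a,d}$, with ties broken in a fixed order.

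The minimum exists because only finitely many triples have a penalty below any given level. The set of matrices $[k]$ for which a given $u$ is admissible is a finite union of projections of closed sets. It is therefore Borel, and $\hat u$ is measurable.

To remove the dependence on the order of the list, compute $\hat u$ for each of the $M!$ orderings, return its coordinates to the original order, and average. Call the result $\bar u$.

Now let $n\ge4$ and $l=\lfloor n/4\rfloor$. For $m/2<M\le m$, let $\hat g_M(x)$ be the last coordinate of $\bar u$ for the list $X_1,\dots,X_{M-1},x$ with responses $Y_1,\dots,Y_l$. Our estimator $\hat g$ is the average of the $\hat g_M$. For $n<4$, we set $\hat g=0$.

The analysis has three parts. First, after few deletions, the kernel matrix is close to a low-rank matrix plus a diagonal one, so that the values of $g$ are admissible. Second, all admissible vectors lie near one subspace, even though they may use different approximations of the kernel matrix. This bounds the local entropy of $\mathcal N_{k,a,d}$ by a multiple of $d$. Third, averaging over $M$ transfers the bound from the sample points to $L^2(P)$.

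In the following, $A$ and the dimensions are those of the kernel $k$.

**Theorem 6.** *Assume (g1) and (Y). For $k\in\mathcal K$ satisfying (k1) and $\lambda>0$, let*
$$R(k,\lambda)=A(\lambda)+\frac{v\,(N_\infty(\lambda)+1+\log(1/\pi_k))}n+\frac{C^2N_2(\lambda)}m .$$
*For every $t>0$, with probability at least $1-e^{-t}$, we have*
$$\|\hat g-g\|^2_{L^2(P)}\le D\Big(\inf_{k,\lambda}R(k,\lambda)+\frac{vt}n\Big).$$
*The risk of $\hat g$ is at most $D\inf_{k,\lambda}R(k,\lambda)$. For any $k$ satisfying (k2), we may replace $R(k,\lambda)$ in both statements by*
$$\log^2(2m)A(\lambda)+\frac{v\,(\log(2m)(N_\infty(\lambda)+1)+\log(1/\pi_k))}n+\frac{C^2N_{2,\kappa}(\lambda)}m .$$

The estimator does not depend on $t$, $\kappa$, the eigenvalues or the approximation error. Under (k2), we have $N_\infty\le N_2\le\kappa/\lambda$. Hence Theorem 6 recovers the rate $n^{-\beta/(1+\beta)}$ of [19] under the weaker assumption $g\in[L^2(P),H]_{\beta,\infty}$. The collection may contain Gaussian kernels with widths tending to zero, together with kernels of unrelated types.

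## 5 Discussion

We have found the minimax risk of RKHS regression as a function of the spectrum. If $P$ is known, only the eigenvalues above the regularisation level contribute. If $P$ is unknown, the remaining eigenvalues contribute through the sum of their squares, and unlabelled covariates reduce this contribution as effectively as labelled ones. Shrinkage estimators pay for the sum of these eigenvalues instead.

The results have limitations. The lower bounds concern the least favourable kernel and design with a given spectrum, so a particular problem may be easier. The bounds of Theorem 4 differ by a factor of $\log^2(2m)$. As in [19], the estimator needs $C$ and $\sigma$. It also involves a combinatorial search, and we do not know whether (2) can be attained in polynomial time for all designs.

## Appendix A: Proof of the Minimax Bounds for a Fixed RKHS

We construct the least favourable distributions in Subsection A.1 and combine them with Theorem 6 in Subsection A.2.

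### A.1 Auxiliary Results

In this subsection, $k$ is the linear kernel on $\ell^2$, which has basis $(e_j)$. The positive eigenvalues of $T_k$ are those of $\Sigma=\mathbb E(X\otimes X)$. We write $\mu_j$ for $\bar\mu_j$. Fix $\lambda\in(0,\mu_1)$ and $q\in(0,1)$ with $\omega(\lambda)=64C^2q$, and let $d=N_\infty(\lambda)\ge1$.

Each construction has $g=\langle w,\cdot\rangle$ on the support of $P$, with $\|g\|^2_{L^2(P)}=C^2q$ and $\lambda\|w\|^2\le16C^2q$. This implies (g2). Indeed, by the concavity and monotonicity of $\omega$,
$$A(\lambda')\le\min(\|g\|^2_{L^2(P)},\lambda'\|w\|^2)\le\min(1,\lambda'/\lambda)\,\omega(\lambda)\le\omega(\lambda').$$

The first lemma is a standard application of Assouad's method.

**Lemma 7.** *Suppose that $vd/n\ge4C^2q$. Every estimator, even one depending on $P$, has maximum risk at least $C^2q/16$. The distributions can be chosen with $k(X,X)\le\lambda d/q$. If $\sigma\ge C$, they can be chosen with $k(X,X)\le\lambda d$.*

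**Proof** Let $q'=q$, or let $q'=1$ for the last claim. Let $J$ be uniform on $\{1,\dots,d\}$ and let $\theta\in\{-1,1\}^d$. With probability $q'$, set
$$X=(\lambda d/q')^{1/2}e_J,\qquad g(X)=C(q/q')^{1/2}\theta_J .$$
Otherwise, set $X=0$ and $g(X)=0$. The noise is $N(0,\sigma^2)$. Then $\Sigma$ has $d$ eigenvalues equal to $\lambda$, and $\lambda\|w\|^2=C^2q$. The distribution $P$ does not depend on $\theta$.

Suppose that two values of $\theta$ differ in one coordinate. One minus the Hellinger affinity between the corresponding laws of $(X,Y)$ is
$$\frac{q'}d\Big(1-\exp\Big(-\frac{C^2q}{2q'\sigma^2}\Big)\Big)\le\frac{2C^2q}{vd}\le\frac1{2n},$$
where the exponential is read as zero if $\sigma=0$. The affinity for the whole sample is therefore at least $1/2$.

The two error probabilities of any test sum to at least half of the squared affinity. Hence, for uniform $\theta$, every estimator of $\theta_j$ is wrong with probability at least $1/16$. Each atom at which $\hat g$ has the wrong sign contributes at least $C^2q/d$ to the squared error. ∎

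The next lemma is the source of the term involving $N_2$.

**Lemma 8.** *Let $\ell=4mq$ and $\nu\ge0$. Suppose that $\ell\ge1$ and*
$$\sum_{j\,:\,\nu\le\mu_j<\lambda}(\mu_j/\lambda)^2\ge8\ell .$$
*Every estimator has maximum risk at least $C^2q/2$, even if there is no noise and all $m$ responses are observed. The distributions can be chosen with $k(X,X)\le\min(\lambda N_1(\lambda)/q,\ m\lambda^2/\nu)$.*

**Proof** Replace by zero each $\mu_j$ with $j>d$ and $\mu_j<\nu$.

*The blocks.* Let $j_0=d$ and $\nu_0=\lambda$. Given $j_{i-1}$, let $p_i$ be the least $p\ge1$ with $p\mu_{j_{i-1}+p}\ge\lambda\ell$, and stop if there is none. Put
$$j_i=j_{i-1}+p_i,\qquad B_i=\{j_{i-1}+1,\dots,j_i\},\qquad\nu_i=\mu_{j_i}.$$
The minimality of $p_i$ gives $\lambda\ell\le p_i\nu_i\le\lambda\ell+\nu_i\le2\lambda\ell$.

For $p<p_i$, we have $\mu_{j_{i-1}+p}\le\min(\nu_{i-1},\lambda\ell/p)$. Hence
$$\sum_{j\in B_i}\mu_j^2\le\int_0^\infty\min(\nu_{i-1},\lambda\ell/x)^2\,dx+\nu_{i-1}^2\le3\lambda\ell\nu_{i-1}.$$
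If the construction stops at step $i$, the same bound holds for the sum over all $j>j_{i-1}$. Adding these bounds gives $8\ell\lambda^2\le3\lambda\ell(\lambda+\sum_{i\ge1}\nu_i)$, so $\sum_{i\ge1}\nu_i>\lambda$.

Let $b$ be the least integer with $\sum_{1\le i\le b}\nu_i\ge\lambda$. From now on, $i$ ranges over $1,\dots,b$. We have
$$\sum_i\nu_i\le2\lambda,\qquad\sum_i\frac1{p_i}\le\sum_i\frac{\nu_i}{\lambda\ell}\le\frac2\ell.\tag{6}$$
Choose $0<\nu_i'\le\nu_i$ with $\sum_i\nu_i'=\lambda$.

*The distributions.* Let $(\theta_j)$ be a sequence of signs. Let $\zeta\sim\mathrm{Bernoulli}(q)$, let $\eta$ be a uniform sign and let $J_i$ be uniform on $B_i$, all independent. Set
$$X=\frac{\zeta\eta}4\sum_i\Big(\frac{p_i\nu_i'}q\Big)^{1/2}\theta_{J_i}e_{J_i},\qquad Y=C\zeta\eta .$$
Let $z_i=p_i^{-1/2}\sum_{j\in B_i}\theta_je_j$ and $z=\sum_i(\nu_i')^{1/2}z_i$, so that $\|z\|^2=\lambda$. Then $Y=\langle w,X\rangle$ for $w=4Cq^{1/2}z/\lambda$, and $\lambda\|w\|^2=16C^2q$.

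If $\Pi_i$ is the projection onto the coordinates in $B_i$, then
$$16\,\Sigma=z\otimes z+\sum_i\nu_i'(\Pi_i-z_i\otimes z_i).$$
The positive eigenvalues of the right-hand side are $\lambda\le\mu_1$, and $\nu_i'$ with multiplicity $p_i-1$. Since $\nu_i'\le\mu_j$ for all $j\in B_i$, assumption ($\mu$) holds.

We also have $\|X\|^2\le\sum_ip_i\nu_i/(16q)$. This is at most $\lambda N_1(\lambda)/q$. It is also at most $b\lambda m/2\le m\lambda^2/\nu$, because $b\nu\le2\lambda$ by (6).

*The risk.* Let the $\theta_j$ be independent uniform signs, and condition on $\zeta=1$ for a new observation. By (6), its covariate shares a non-zero coordinate with one of $X_1,\dots,X_m$ with probability at most $mq\sum_i1/p_i\le1/2$.

Condition on all of the variables $\zeta$ and $J_i$, for the sample and the new observation, and suppose that no coordinate is shared. The signs $\theta_{J_i}$ of the new observation are then independent of the sample. Its sign $\eta$ is therefore uniform given the sample and the products $\eta\theta_{J_i}$, and so given the sample and $X$. Every prediction of $g(X)=C\eta$ has conditional squared error at least $C^2$. The average risk is thus at least $C^2q/2$. ∎

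**Lemma 9.** *Suppose that $m=n$ and $\sum_{j>d}\mu_j>8\lambda nq$. There is a distribution with $k(X,X)\le\lambda N_1(\lambda)/q$ under which every shrinkage estimator, clipped or not, has risk at least $3C^2q/32$.*

**Proof** Choose a finite set $I$ of indices greater than $d$ with $\tau=\sum_{j\in I}\mu_j\ge8\lambda nq$. Let $\mathbb P(J=j)=\mu_j/\tau$ for $j\in I$, and let $\zeta\sim\mathrm{Bernoulli}(q)$ be independent of $J$. Set
$$X=\zeta(2q)^{-1/2}(\lambda^{1/2}e_1+\tau^{1/2}e_J),\qquad Y=C\zeta .$$
Then $\Sigma\preceq\lambda e_1\otimes e_1+\sum_{j\in I}\mu_je_j\otimes e_j$, so ($\mu$) holds. We may take $w=C(2q/\lambda)^{1/2}e_1$.

With probability at least $1/2$, at most $2nq$ covariates are non-zero. We work on this event. Let $I'$ be the set of observed values of $J$. The vector $C(2q/\tau)^{1/2}\sum_{j\in I'}e_j$ interpolates the data. Hence a shrinkage estimator $\hat w$ satisfies $\|\hat w\|^2\le4C^2nq^2/\tau$, and it is supported on $\{1\}\cup I'$.

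At a new covariate with $\zeta=1$ and $J\notin I'$, we have
$$\langle\hat w,X\rangle^2\le\frac{\lambda\|\hat w\|^2}{2q}\le\frac{C^2}4 .$$
The error there is at least $C/2$, and clipping has no effect. Finally, $\mathbb P(J\in I')\le2nq\lambda/\tau\le1/4$ for the new covariate. The risk is at least $\frac12\cdot\frac{3q}4\cdot\frac{C^2}4$. ∎

### A.2 Main Results

**Proof of Theorems 1, 2 and 4** We start with the upper bounds. The zero estimator has risk $\|g\|^2_{L^2(P)}\le\min(C^2,2\omega(\bar\mu_1))$. We may therefore assume that $\Phi$ is smaller than $\min(C^2,\omega(\bar\mu_1))$. The infimum in $\Phi$ can then be restricted to $\lambda<\bar\mu_1$, for which the sequence $\bar\mu$ has $N_\infty(\lambda)\ge1$.

The quantities $N_\infty$, $N_2$ and $N_\infty+N_{2,\kappa}$ are non-decreasing in each eigenvalue, and $C^2/m\le v/n$. The bounds for unknown $P$ now follow from Theorem 6 with $\mathcal K=\{k\}$.

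For known $P$, estimate $\langle g,\phi_j\rangle$ by $n^{-1}\sum_{i\le n}Y_i\phi_j(X_i)$ for each $j$ with $\mu_j\ge\lambda$. Each estimate has variance at most $v/n$, because $\mathbb E(Y^2\mid X)\le v$. By (3), the resulting series estimator has risk at most $2A(\lambda)+vN_\infty(\lambda)/n$.

For the lower bounds, let $N$ be the relevant one of $0$, $N_2$, $N_1$ and $N_{2,\kappa}$. We have
$$\Phi(N)\ge\min(C^2,\omega(\bar\mu_1),v/n)>0.\tag{7}$$
Choose $\lambda\in(0,\bar\mu_1)$ with $\omega(\lambda)=\Phi(N)/2$. Let $q=\Phi(N)/(128C^2)$ and $d=N_\infty(\lambda)$. The definition of $\Phi$ gives
$$\frac{vd}n+\frac{C^2N(\lambda)}m\ge64C^2q .$$

If $vd/n\ge4C^2q$, we apply Lemma 7. This is always the case when $N=0$. For Theorem 4, note that $\lambda d\le\sum_j\bar\mu_j\le\kappa$.

Otherwise, we have $1\le d<4mq$ and $N(\lambda)-d\ge56mq$. We apply Lemma 8 with $\nu=0$ for Theorem 1, Lemma 8 with $\nu=m\lambda^2/\kappa$ for Theorem 4, and Lemma 9 for Theorem 2. In every case, the maximum risk is at least $C^2q/16=\Phi(N)/2048$. ∎

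**Proof of Corollary 3** For $\lambda\le1$, we have $N_\infty(\lambda)\asymp\lambda^{-p}$, and $N_2(\lambda)\asymp\lambda^{-p}$ if $p<2$. Furthermore, $N_2=\infty$ if $p\ge2$, and $N_1=\infty$ if $p\ge1$. The result follows from Theorems 1 and 2. ∎

**Proof of Corollary 5** For $\lambda\le n^{-2}$, we have $N_\infty(\lambda)=n+1$. For $n^{-2}<\lambda\le1$, we have
$$N_\infty(\lambda)=1,\qquad N_2(\lambda)=1+n^{-3}\lambda^{-2},\qquad N_1(\lambda)=1+(n\lambda)^{-1}.$$
Optimising over $\lambda$ gives $\Phi(0)\asymp n^{-1}$ and $\Phi(N_2)\asymp n^{-1}+(n^3m)^{-1/5}$. For $m=n$, it gives $\Phi(N_1)\asymp n^{-2/3}$.

It remains to check that the distributions used for Theorems 1 and 2 satisfy (k2). They have
$$k(X,X)\le\lambda N_1(\lambda)/q\le128(\lambda+1/n)/\Phi .$$
Here $\lambda=\Phi^2/4\le\Phi$, and $1/n\le\Phi$ by (7). Hence $k(X,X)\le256$. ∎

## Appendix B: Proof of the Oracle Inequality for a Collection of RKHSs

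We assume that $C=1$, so that $v\ge1$. Theorem 6 is trivial for $n<4$. We therefore let $n\ge4$, $l=\lfloor n/4\rfloor$ and $m/2<M\le m$, so that $M>2l$. In Lemmas 11–13, the matrices $[h]$ are formed from $M$ i.i.d. points $X_i\sim P$.

### B.1 Auxiliary Results

For $s>0$ and a symmetric matrix $Q$, define the norm
$$\|Q\|_{(s)}=\min\{b+\operatorname{tr}(W)/s:\ b\ge0,\ W\succeq0\text{ diagonal},\ \pm Q\preceq bI+W\}.$$
By definition, there is a diagonal matrix $\Lambda$ such that
$$\pm Q\preceq\|Q\|_{(s)}\Lambda,\qquad\Lambda\succeq I,\qquad\operatorname{tr}(\Lambda-I)\le s.\tag{8}$$
At most $s$ indices have $\Lambda_{ii}>2$. Deleting them leaves a matrix of operator norm at most $2\|Q\|_{(s)}$.

**Lemma 10.** *Let $\Gamma$ be the Gram matrix of at most $M$ i.i.d. vectors $Z_i$ in a separable Hilbert space, and let $\Sigma=\mathbb E(Z_1\otimes Z_1)$. Then*
$$\mathbb E\|\Gamma\|_{(s)}\le27M(\|\Sigma\|+\operatorname{tr}(\Sigma)/s).$$

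**Proof** We may assume that $0<\operatorname{tr}\Sigma<\infty$. Since $\Gamma\succeq0$, only the constraint $\Gamma\preceq bI+W$ matters. It is strictly feasible, so semidefinite duality gives
$$\|\Gamma\|_{(s)}=\max\{\operatorname{tr}(\Gamma\Theta):\ \Theta\succeq0,\ \operatorname{tr}\Theta\le1,\ \Theta_{ii}\le1/s\}.$$
Given such a $\Theta$, let $\gamma\sim N(0,\Theta)$ and $x_i=\Theta_{ii}^{1/2}\operatorname{sign}(\gamma_i)$. Then $\mathbb E(x\gamma^{\mathsf T})=(2/\pi)^{1/2}\Theta$. Expanding the covariance of $x-(2/\pi)^{1/2}\gamma$ shows that $\mathbb E(xx^{\mathsf T})\succeq(2/\pi)\Theta$. Hence $\|\Gamma\|_{(s)}\le(\pi/2)U^2$, where
$$U=\sup\Big\{\Big\|\sum_ix_iZ_i\Big\|:\ \|x\|\le1,\ \|x\|_\infty\le s^{-1/2}\Big\}.$$

Let $b=(M\|\Sigma\|)^{1/2}$ and $\varphi(y)=\sup_{|x|\le s^{-1/2}}(xy-bx^2/2)$. The function $\varphi$ is $s^{-1/2}$-Lipschitz and satisfies $0\le\varphi(y)\le y^2/(2b)$. Therefore
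$$U\le\frac b2+\sup_{\|z\|\le1}\sum_i\varphi(\langle z,Z_i\rangle)\le b+\sup_{\|z\|\le1}\Big|\sum_i\big(\varphi(\langle z,Z_i\rangle)-\mathbb E\varphi(\langle z,Z_i\rangle)\big)\Big|.$$
Let the $\varepsilon_i$ be independent Rademacher variables. By symmetrisation and contraction (Lemma 6.3 and Theorem 4.12 of [15]), the root mean square of the last supremum is at most
$$4s^{-1/2}\Big(\mathbb E\Big\|\sum_i\varepsilon_iZ_i\Big\|^2\Big)^{1/2}\le4(M\operatorname{tr}(\Sigma)/s)^{1/2}.$$
Thus $\mathbb EU^2\le17M(\|\Sigma\|+\operatorname{tr}(\Sigma)/s)$, and $17\pi/2\le27$. ∎

In the setting of Lemma 10, Rudelson's inequality [22] gives
$$\mathbb E\|\Gamma\|\le D\big(M\|\Sigma\|+\log(M)\,\mathbb E\max_i\|Z_i\|^2\big).\tag{9}$$
The logarithm can be taken to be $\log M$ because, after symmetrisation, one conditions on vectors which span at most $M$ dimensions.

We also use the following elementary bound. If $U$ is a sum of independent $[0,1]$-valued variables, then
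$$\mathbb Ee^{xU}\le e^{2x\mathbb EU}\quad\text{for }0\le x\le1.\tag{10}$$

**Lemma 11.** *Let $h\in L^2(P\otimes P)$ be symmetric with $\|T_h\|\le\lambda$.*

*(i) If $\|h\|^2_{L^2(P\otimes P)}\le s\lambda^2$, then $\mathbb E\|[h]\|_{(s)}\le240M\lambda$.*

*(ii) If $|h|\le M\lambda$ and $\int h(x,y)^2dP(y)\le2M\lambda^2$ for almost every $x$, then $\mathbb E\|[h]\|\le DM\lambda\log M$.*

**Proof** For $I\subseteq\{1,\dots,M\}$, let $Q^I$ retain those entries of $[h]$ which have exactly one index in $I$. Then $[h]$ is twice the average of $Q^I$ over all $I$, so it suffices to bound $Q^I$ for fixed $I$.

Let $J=I^c$, and let $B=(h(X_i,X_j))_{i\in I,j\in J}$. Let $\Gamma$ be the Gram matrix of the vectors $h(\cdot,X_j)\in L^2(P)$ for $j\in J$. These vectors have second-moment operator $T_h^2$. Given $X_J=(X_j)_{j\in J}$, the rows of $B$ are i.i.d. with second-moment matrix $\Gamma$.

(i) Let $\alpha=\|\Gamma\|_{(s)}$. We have $\mathbb E\operatorname{tr}\Gamma\le Ms\lambda^2$, and Lemma 10 gives $\mathbb E\alpha\le54M\lambda^2$.

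Fix $X_J$ and take $\Lambda$ as in (8) for $\Gamma$. The rows of $B\Lambda^{-1/2}$ have a second-moment matrix with norm at most $\alpha$ and trace at most $\operatorname{tr}\Gamma$. By Lemma 10, the quantity $\alpha'=\|B\Lambda^{-1}B^{\mathsf T}\|_{(s)}$ has conditional mean at most $27M(\alpha+\operatorname{tr}(\Gamma)/s)$.

Take $\Lambda'$ as in (8) for $B\Lambda^{-1}B^{\mathsf T}$. Then $\|\Lambda'^{-1/2}B\Lambda^{-1/2}\|^2\le\alpha'$, so $\pm Q^I\preceq(\alpha')^{1/2}\operatorname{diag}(\Lambda',\Lambda)$. This shows that $\|Q^I\|_{(s)}^2\le9\alpha'$. Hence
$$\mathbb E\|Q^I\|_{(s)}^2\le9\cdot27\cdot55\,M^2\lambda^2\le(120M\lambda)^2 .$$

(ii) By (9), we have $\mathbb E\|\Gamma\|\le DM\lambda^2\log M$. Let $B_i$ be a row of $B$. Given $X_i$, the quantity $\|B_i\|^2/(M\lambda)^2$ is a sum of independent $[0,1]$-valued variables with total mean at most $2$. By (10) and Jensen's inequality,
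$$\mathbb E\max_i\|B_i\|^2\le(4+\log M)M^2\lambda^2 .$$
Applying (9) to the rows of $B$ given $X_J$ yields $\mathbb E\|B\|^2\le DM^2\lambda^2\log^2M$. Finally, $\|Q^I\|=\|B\|$. ∎

We next obtain exponential tails by deleting a few more points. Call a norm $\|\cdot\|_*$ on symmetric matrices a *Schur norm* if
$$\|\Xi\circ Q\|_*\le(\max_i\Xi_{ii})\|Q\|_*\quad\text{for all }\Xi\succeq0,$$
where $\circ$ is the entrywise product. The operator norm and $\|\cdot\|_{(s)}$ are Schur norms, by the Schur product theorem. So is the largest absolute row sum, because $|\Xi_{ij}|\le\max_i\Xi_{ii}$.

**Lemma 12.** *Let $\|\cdot\|_*$ be a Schur norm and let $h$ be symmetric with $b=\mathbb E\|[h]\|_*<\infty$. Let $\Delta$ be the least value of $|G^c|$ for which $\|[h]_G\|_*\le6b$. Then $\mathbb Ee^{\Delta/64}\le2$.*

**Proof** Write $Q(x)$ for the matrix $[h]$ formed from $x\in S^M$. The set $\mathcal A=\{y:\|Q(y)\|_*\le2b\}$ has probability at least $1/2$. Let
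$$\delta(x)^2=\min_\nu\sum_i\nu(y_i\ne x_i)^2,$$
where $\nu$ ranges over the finitely supported probability measures on $\mathcal A$. Talagrand's convex distance inequality (Theorem 4.1.1 of [25]) states that $\mathbb Ee^{\delta^2/4}\le1/\mathbb P(\mathcal A)\le2$.

Fix $x$ and a minimising $\nu$. Let $G=\{i:\nu(y_i\ne x_i)\le1/4\}$, so that $|G^c|\le16\delta(x)^2$. Let $Q=Q(x)_G$. For $y\sim\nu$, let $\xi_i$ be the indicator that $i\in G$ and $y_i=x_i$. The matrix $\xi\xi^{\mathsf T}\circ Q$ equals $\xi\xi^{\mathsf T}\circ Q(y)$, so its norm is at most $2b$. The same is true of its mean under $\nu$.

Write $\mathbb E_\nu(\xi\xi^{\mathsf T})=zz^{\mathsf T}+\Xi$, where $z$ is the mean of $\xi$ and $\Xi$ is its covariance matrix. We have $z_i\ge3/4$ on $G$ and $\Xi_{ii}\le3/16$. Using the Schur property twice gives
$$\tfrac9{16}\|Q\|_*\le\|zz^{\mathsf T}\circ Q\|_*\le2b+\tfrac3{16}\|Q\|_* .$$
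Hence $\|Q\|_*\le6b$, and so $\Delta\le16\delta^2$. ∎

We can now decompose the kernel matrix. We treat the two bounds of Theorem 6 together by setting
$$(a,N)=(1,N_2(\lambda))\ \text{ under (k1)},\qquad\text{or}\qquad(a,N)=(\lceil25+6\log m\rceil,N_{2,\kappa}(\lambda))\ \text{ under (k2)}.\tag{11}$$

**Lemma 13.** *Let $\Psi_{ij}=\mu_j^{1/2}\phi_j(X_i)$ for $j\le N_\infty(\lambda)$. There is a function $\Delta\ge0$ of the covariates with $\mathbb Ee^{\Delta/192}\le2$ for which the following holds almost surely. There exist $G$ with $|G^c|\le N+\Delta$, and $F$ with at most $a$ non-zero entries in each row and column, such that*
$$\|([k]-\Psi\Psi^{\mathsf T}-F)_G\|\le DaM\lambda .$$

**Proof** Let $h=\sum_{\mu_j<\lambda}\mu_j\phi_j\otimes\phi_j$. Almost surely, the matrix $[k]-\Psi\Psi^{\mathsf T}-[h]$ is diagonal. We include it in $F$.

Under (k1), let $s=\|h\|^2_{L^2(P\otimes P)}/\lambda^2\le N$. If $s=0$, there is nothing more to prove. Otherwise, we apply Lemma 11(i) and Lemma 12 with the norm $\|\cdot\|_{(s)}$, and then delete at most $s$ further indices using (8).

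Under (k2), write $h=h_1+h_2$, where $h_1$ contains the terms with $\mu_j\ge m\lambda^2/\kappa$. We treat $h_1$ as above, with $s=N$. For almost every $x$,
$$\int h_2(x,y)^2dP(y)\le\frac{m\lambda^2}\kappa\sum_j\mu_j\phi_j(x)^2\le2M\lambda^2 .$$
Let $\chi$ be the indicator that $|h_2|>M\lambda$. Then $\int|h_2\chi|(x,y)\,dP(y)\le2\lambda$ and $\int\chi(x,y)\,dP(y)\le2/M$.

The first inequality and Schur's test give $\|T_{h_2(1-\chi)}\|\le3\lambda$. By Lemma 11(ii), we have $\mathbb E\|[h_2(1-\chi)]\|\le DM\lambda\log M$. The second inequality and (10) show that the largest row sum of $[\chi]$ has mean at most $4+\log M$.

Apply Lemma 12 to these two matrices, with the operator norm and the largest row sum respectively. Let $G$ be the set which remains after all deletions. The matrix $[h_2\chi]_G$ has at most $a-1$ non-zero entries in each row and column, and we include it in $F$. Let $\Delta$ be the sum of the three variables given by Lemma 12. Hölder's inequality gives $\mathbb Ee^{\Delta/192}\le2$. ∎

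The next two lemmas are deterministic. For $z\in\mathbb R^M$, let
$$\rho(z)=\Big(\sum_i\min(z_i^2,4)\Big)^{1/2}.$$
The function $\rho$ is subadditive, and $\rho(bz)\le\rho(z)$ for $|b|\le1$. We have $\rho(z)\le\|z\|$, with equality if $\|z\|_\infty\le2$.

**Lemma 14.** *For every finite set of $(k,a,d)$-admissible vectors, there is a subspace $E$ of dimension at most $d$ such that each vector $u$ in the set satisfies $\rho(u-z)\le7s_d^{1/2}$ for some $z\in E$.*

**Proof** For each vector, choose $(G,\Psi,w,F)$ as in (4), and let $\tau=\|([k]-\Psi\Psi^{\mathsf T}-F)_G\|$. Use primes for a choice with the smallest value of $\tau$. Let $E$ be the column span of $\Psi'$.

Consider any $u$ in the set. Restricted to $G_1=G\cap G'$, the matrix $\Psi\Psi^{\mathsf T}-\Psi'\Psi'^{\mathsf T}$ has rank at most $2d/a$ and is within $2\tau$ of $F^0=F'-F$ in operator norm.

Take a maximal list of pairs $(i_r,j_r)\in G_1^2$ such that
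$$|F^0_{i_rj_r}|>2\tau,\qquad F^0_{i_rj_{r'}}=0\ \text{ for }r\ne r'.$$
The submatrix of $F^0$ with rows $i_r$ and columns $j_r$ is diagonal. It remains invertible after any perturbation of norm at most $2\tau$. Hence the list has length at most $2d/a$.

Delete from $G_1$ every $i$ such that $F^0_{ij_r}\ne0$ or $F^0_{i_ri}\ne0$ for some $r$. Since $F^0$ has at most $2a$ non-zero entries in each row and column, this removes at most $8d\le8s_d$ indices. Call the remaining set $G_2$.

By the maximality of the list, all entries of $F^0$ on $G_2$ are at most $2\tau$ in absolute value. Thus $\|F^0_{G_2}\|\le4a\tau$. Restricting all vectors and matrices to $G_2$, we obtain
$$\Psi\Psi^{\mathsf T}\preceq\Psi'\Psi'^{\mathsf T}+6a\tau I .$$
Let $\Pi$ be the projection of $\mathbb R^{G_2}$ onto the orthogonal complement of the columns of $\Psi'$. Then $\|\Pi\Psi\|^2\le6a\tau$. Hence some $z\in E$ satisfies $\sum_{i\in G_2}(\Psi w-z)_i^2\le6a\tau\|w\|^2$.

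By (4) and the Cauchy–Schwarz inequality, we have $\sum_{i\in G_2}(u-z)_i^2\le7(s_d-|G^c|)$. Since $|G_2^c|\le|G^c|+9s_d$, it follows that $\rho(u-z)^2\le43s_d$. ∎

**Lemma 15.** *For all $y\in\mathbb R^M$, we have*
$$\sum_{u\in\mathcal N_{k,a,d}}\exp\Big(-\frac{d\|u-y\|^2}{32s_d}\Big)\le e^{15d}.$$

**Proof** Let $\eta\ge7s_d^{1/2}$, and let $u_1,\dots,u_J\in\mathcal N_{k,a,d}$ have pairwise distances in $[12\eta,48\eta]$. We first show that
$$J\le e^{14d}.\tag{12}$$
By Lemma 14, there are points $z_j$ in a subspace $E$ of dimension at most $d$ with $\rho(u_j-z_j)\le\eta$. Define
$$f(z)=\exp\Big(-\frac d{\eta^2}\sum_{i=1}^M(1-e^{-z_i^2})\Big).$$
The sum in the exponent lies between $\rho(z)^2/5$ and $\rho(z)^2$. For $j\ne j'$, we have $\rho((z_j-z_{j'})/48)\le3\eta$ and $\rho(z_j-z_{j'})\ge10\eta$. Hence
$$f((z_j-z_{j'})/48)\ge e^{-9d},\qquad f(z_j-z_{j'})\le e^{-20d}.\tag{13}$$

If the $\nu_i$ are independent Poisson variables with mean $d/\eta^2$, then $f(z)=\mathbb E\exp(-\sum_i\nu_iz_i^2)$. For fixed $(\nu_i)$, write $\sum_i\nu_iz_i^2=\|Bz\|^2/2$ on $E$, where $B:E\to\mathbb R^d$ is linear. For $\gamma\sim N(0,I_d)$ and $0<b\le1$, we have
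$$\sum_{j,j'}\exp(-b^2\|B(z_j-z_{j'})\|^2/2)=\mathbb E\Big|\sum_j\exp(\mathrm i\langle b\gamma,Bz_j\rangle)\Big|^2 .$$
The density of $b\gamma$ is at most $b^{-d}$ times that of $\gamma$. Taking $b=1/48$ and averaging over $(\nu_i)$ gives
$$\sum_{j,j'}f((z_j-z_{j'})/48)\le48^d\sum_{j,j'}f(z_j-z_{j'}).$$
Together with (13), this gives $J^2e^{-9d}\le e^{4d}(J+J^2e^{-20d})$, which implies (12).

Let $r=84s_d^{1/2}$. By (12), a subset of $\mathcal N_{k,a,d}$ of diameter at most $4r$ has at most $e^{14d}$ points. Now consider a subset of diameter at most $4r'$, where $r'\ge r$. Applying (12) to a maximal $r'$-separated subset splits it into at most $e^{14d}$ parts of diameter at most $2r'$.

By induction, a ball of radius $2^jr$ contains at most $e^{14dj}$ points of $\mathcal N_{k,a,d}$ for $j\ge1$. Since $r^2/(32s_d)\ge14$, the sum in the statement is at most
$$e^{14d}+\sum_{j\ge2}\exp(14d(j-4^{j-1}))\le e^{15d}.\qquad∎$$

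### B.2 Main Results

We first bound the error at the sample points. Fix $k$ and $\lambda$, take $(a,N)$ from (11), and let
$$R=a^2A(\lambda)+\frac{v\,(a(N_\infty(\lambda)+1)+\log(1/\pi_k))}n+\frac Nm .$$
Note that $nR/v\ge1$.

**Theorem 16.** *Let $\bar u$ be computed from $X_1,\dots,X_M$ and $Y_1,\dots,Y_l$, and let $W_M=M^{-1}\sum_{i\le M}(\bar u_i-g(X_i))^2$. Then*
$$\mathbb E\exp(cnW_M/v)\le\exp(DnR/v).$$

**Proof** By convexity, it suffices to prove the bound for $\hat u$ computed from a uniformly random ordering of the list. The reordered covariates are i.i.d., and we again denote them by $X_i$. Given these covariates, $L$ is a uniformly random set of size $l$. Let $\mathbb E_X$ denote expectation given the covariates. Write $\mathbf g=(g(X_i))_{i\le M}$ and
$$\mathcal E(u)=\frac{l\|u-\mathbf g\|^2}{vM},\qquad Z(u)=\frac1{8v}\sum_{i\in L}\big((Y_i-u_i)^2-(Y_i-\mathbf g_i)^2\big).$$
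For every $d$, we have $\mathcal E(u)=d\|u-\mathbf g\|^2/s_d$.

*Step 1: a fixed vector.* Fix $u\in[-1,1]^M$ and let $x_i=(u_i-\mathbf g_i)^2/(8v)\in[0,1/2]$. By (Y),
$$\mathbb E_X(e^{-Z(u)}\mid L)\le\exp\Big(-\frac34\sum_{i\in L}x_i\Big),\qquad\mathbb E_X(e^{Z(u)}\mid L)\le\exp\Big(\frac54\sum_{i\in L}x_i\Big).$$
The mean of a convex function of a sum does not decrease when sampling without replacement is changed to sampling with replacement (Theorem 4 of [10]). On $[0,1/2]$, we have $e^{-3x/4}\le1-x/2$ and $e^{5x/4}\le1+2x$. Hence
$$\mathbb E_Xe^{-Z(u)}\le e^{-\mathcal E(u)/16},\qquad\mathbb E_Xe^{Z(u)}\le e^{\mathcal E(u)/4}.\tag{14}$$

*Step 2: selection.* Let
$$\Upsilon=\sum_{k',a',d'}\ \sum_{u\in\mathcal N_{k',a',d'}}\pi_{k'}\exp\big(-17d'-Z(u)+\mathcal E(u)/32\big).$$
By (14) and Lemma 15, we have $\mathbb E_X\Upsilon\le\sum_{d'\ge1}d'e^{-2d'}\le1$.

Let $d\ge a$ and $u\in\mathcal N_{k,a,d}$ depend only on the covariates. Since $\hat u$ minimises (5),
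$$e^{\mathcal E(\hat u)/32}\le\Upsilon\exp\big(Z(u)+17d+\log(1/\pi_k)\big).$$
Taking square roots and applying the Cauchy–Schwarz inequality and (14) gives
$$\mathbb E_Xe^{\mathcal E(\hat u)/64}\le\exp\big(\mathcal E(u)/8+9d+\log(1/\pi_k)\big).\tag{15}$$

*Step 3: an admissible vector near $\mathbf g$.* Let $u^0\in[-1,1]^M$ be a grid vector with $\|u^0-\mathbf g\|\le1$. Take $\Psi$, $F$, $G$ and $\Delta$ from Lemma 13, and take $w$ from (3). Then $(\Psi w)_i=f_\lambda(X_i)$ and $\lambda\|w\|^2\le2A(\lambda)$.

Delete from $G$ also the indices with $|f_\lambda(X_i)-\mathbf g_i|>1$, and let
$$U=\sum_{i\le M}\min\big((f_\lambda(X_i)-\mathbf g_i)^2,1\big).$$
The left-hand side of (4) for $u^0$ is at most $s^0=N+\Delta+2U+2+Da^2MA(\lambda)$. After padding $\Psi$ and $w$ with zeros, we find that $u^0$ is $(k,a,d)$-admissible for
$$d=a(N_\infty(\lambda)+1)+\lceil\theta s^0\rceil,\qquad\text{where }\theta=\frac l{vM}\le1 .$$
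By the maximality of $\mathcal N_{k,a,d}$, it contains a vector $u$ with $\|u-\mathbf g\|\le85s_d^{1/2}$. This means that $\mathcal E(u)\le85^2d$. By (15),
$$\mathbb E_Xe^{\mathcal E(\hat u)/64}\le\exp\big(1000d+\log(1/\pi_k)\big)\le\exp\big(DnR/v+1000\,\theta(\Delta+2U)\big).$$

*Step 4: integration.* Let $b=10^{-6}$. By the conditional Jensen inequality and the Cauchy–Schwarz inequality,
$$\mathbb Ee^{b\mathcal E(\hat u)/64}\le e^{DnR/v}\big(\mathbb Ee^{2000b\theta\Delta}\big)^{1/2}\big(\mathbb Ee^{4000b\theta U}\big)^{1/2}.$$
The first expectation on the right-hand side is at most $2$, by Lemma 13. By (3), we have $\mathbb EU\le2MA(\lambda)$, so (10) shows that the second is at most $\exp(lA(\lambda)/v)$. The result follows because $n/8\le l\le n$. ∎

It remains to move from the sample points to $L^2(P)$.

**Proof of Theorem 6** Let $\mathcal M=\{M:m/2<M\le m\}$. For $M\in\mathcal M$, let
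$$U_M=\|\hat g_M-g\|^2_{L^2(P)},\qquad V_M=(\hat g_M(X_M)-g(X_M))^2\in[0,4].$$
Let $0<\eta\le1/4$. We use the inequalities $e^{-x}\le1-x/2$ and $e^x\le1+2x$ for $x\in[0,1]$.

Given $X_1,\dots,X_{M-1}$ and $Y_1,\dots,Y_l$, the mean of $V_M$ is $U_M$. Conditioning successively, starting with the largest $M$, gives
$$\mathbb E\exp\Big(\eta\sum_{M\in\mathcal M}(U_M/2-V_M)\Big)\le1.\tag{16}$$

Let $\mathcal G_M$ be the $\sigma$-algebra of events determined by $X_1,\dots,X_m,Y_1,\dots,Y_l$ which are invariant under permutations of $X_{l+1},\dots,X_M$. Permuting the list permutes the coordinates of $\bar u$ in the same way. Hence $W_M$ is $\mathcal G_M$-measurable, as are $V_{M'}$ and $W_{M'}$ for $M'>M$. By exchangeability,
$$\mathbb E(V_M\mid\mathcal G_M)=\frac1{M-l}\sum_{l<i\le M}(\bar u_i-g(X_i))^2\le2W_M .$$
Conditioning successively, starting with the smallest $M$, gives
$$\mathbb E\exp\Big(\eta\sum_{M\in\mathcal M}(V_M-4W_M)\Big)\le1.\tag{17}$$

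By (16), (17) and Hölder's inequality,
$$\mathbb E\exp\Big(\frac\eta6\sum_{M\in\mathcal M}U_M\Big)\le\Big(\mathbb E\exp\Big(4\eta\sum_{M\in\mathcal M}W_M\Big)\Big)^{1/3}.$$
Take $\eta=cn/(4v|\mathcal M|)$, where $c\le1/2$ is the constant of Theorem 16. Then $\eta\le1/4$, since $|\mathcal M|\ge n/2$. By Jensen's inequality over $M$ and Theorem 16, the right-hand side is at most $\exp(DnR/v)$.

By convexity, $\|\hat g-g\|^2_{L^2(P)}$ is at most the average of the $U_M$. Therefore
$$\mathbb E\exp\Big(\frac{cn}{24v}\|\hat g-g\|^2_{L^2(P)}\Big)\le\exp(DnR/v).$$
The left-hand side does not depend on $k$, $\lambda$ or the choice made in (11), so we may take the infimum of $R$ over all three. Markov's inequality gives the high-probability bound, and Jensen's inequality gives the bound on the risk. ∎
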